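# Mori contractions on non-compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the contraction theorem, in every dimension, for Kähler manifolds which are weakly pseudoconvex or have bounded geometry. In particular, a weakly pseudoconvex Kähler manifold whose canonical bundle is not nef contains a rational curve. The proof rests on a numerical characterisation of the fibers of Mori contractions, valid on any complex manifold.

## Introduction

Peternell [Pe96] constructed a rational curve and an extremal contraction on a non-algebraic compact Kähler threefold with $K_X$ not nef, under one of three additional hypotheses. These hypotheses and the restriction on the dimension have since been removed. Here we remove compactness.

**Main Theorem.** *Let $(X,\omega)$ be a connected Kähler manifold of dimension $n$ of one of the following kinds.*

*(I) $X$ is weakly pseudoconvex: it has a smooth plurisubharmonic exhaustion function $\psi$.*

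*(II) $(X,\omega)$ has bounded geometry.*

*Assume that $\alpha=\{\omega\}+c_1(K_X)$ is nef. Then:*

*(1) There is a proper holomorphic map $\varphi:X\to Y$ onto a normal complex space, with $\varphi_*\mathcal O_X=\mathcal O_Y$ and $-K_X$ $\varphi$-ample, which contracts a compact curve $C$ if and only if $\alpha\cdot C=0$.*

*(2) If $\alpha$ fails to be Kähler on some relatively compact open set, then $\varphi$ contracts a rational curve $C$ with $0<-K_X\cdot C\le 2n$.*

*In case (I) we have moreover, with no assumption on $\alpha$:*

*(3) If $K_X$ is not nef, then $X$ contains a rational curve $C$ with $0<-K_X\cdot C\le2n$, and $X_c=\{\psi<c\}$ carries an extremal contraction for every large $c$.*

Bounded geometry and nefness are defined in (0.2) and (0.3). An *extremal contraction* is a map as in (1) which is not an isomorphism, and whose contracted curves are proportional as functionals on the closed $(1,1)$-forms of $X$.

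For compact $X$ we have $X_c=X$, and the theorem is known. Threefolds were treated in [Pe96], [Pe99], [HP15] and [HP16]. In all dimensions, the rational curves and the cone theorem are due to Cao–Höring, Hacon–Păun and Ou [CH20], [HP24], [Ou25]; see also [LSWZ26]. The contraction is due to Hacon–Xie [HX26], even for generalised klt pairs.

For non-compact $X$ the closest results concern projective morphisms [Na87], [Fu22], and the case $\alpha=0$ of (I), where Takayama [Ta98] proved that $X$ is holomorphically convex. Both settings provide a positive line bundle, and the first also provides a base. We have neither, and we do not use the compact case.

The proof has three parts.

Sections 1 and 2 concern an arbitrary complex manifold and a compact connected analytic set $Z$ on which $-K_X$ is ample. We show that $Z$ is a fiber of a contraction of a neighborhood exactly when it is cut out by arbitrarily deep ideals which become nef after a bounded twist (2.2). The functions are first constructed formally, and a Newton iteration then makes them holomorphic. The formal part adapts the Kollár–Shokurov connectedness principle and the separation of points in [AS95] and [Ta98]. Filtrations by jumping multiplier ideals are also used in [HX26].

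Section 3 produces these ideals. A pole along a compact set on which $\alpha$ vanishes uses up only a bounded part of the volume of $m\alpha+\omega$. It therefore cannot force a pole along a non-compact set, or along a set where $\alpha\ne0$. This is a variant of the mass concentration of [DP04], carried out with envelopes as in [RW17]. For line bundles, infinite volume is exploited in [NR98] and [Ta98].

Section 4 shows that $\alpha$ is Kähler if nothing is contracted. If a line bundle generates high jets, then Wronskians give positivity of $K_X$, cf. [BS09]. We replace the Wronskian by the Monge–Ampère energy, following the dictionary of [BB10].

Two questions remain open. We do not prove that $Y$ is Kähler when $X$ is non-compact; for compact $X$ see [HX26]. Nor do we prove an analogue of (3) in case (II), where the nef threshold might be reached only at infinity.

## A Motivation

Let $X$ be the total space of a non-torsion flat unitary line bundle on a non-algebraic torus, or a blow-up of it along compact centers. Then $X$ is weakly pseudoconvex and Kähler, but has neither non-constant holomorphic functions nor a positive line bundle. Such manifolds lie outside both the compact and the relative theory.

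Completeness alone does not suffice for (1). Remove a point from $\mathbf P_1\times\mathbf P_1$ and take a complete Kähler metric in the class of bidegree $(2,3)$. Then $\alpha$ is nef and vanishes on one ruling. A map contracting this ruling also contracts the punctured line, so it is not proper.

## Preliminaries

**(0.1)** We write $A=-K_X$, $dd^c=\frac i{2\pi}\partial\bar\partial$ and $\beta_u=\beta+dd^cu$. Curves are compact. Lelong numbers are normalised by $\nu(\log|z|^2,0)=1$. For an ideal $\mathfrak c$, the symbol $|\mathfrak c|^2$ denotes the sum of the squared moduli of local generators.

We use multiplier ideals as in [La04], in particular local vanishing and the following facts:

- $\mathcal J(u)$ is trivial where $\nu(u)<1$;
- $\mathfrak c\subset\mathcal J(\mathfrak c^s)$ for $s\le1$;
- $\mathcal J(\mathfrak c^m\mathfrak d)=\mathfrak c\,\mathcal J(\mathfrak c^{m-1}\mathfrak d)$ for $m\ge n$ (Skoda).

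**(0.2)** *Bounded geometry* means that every point is the center of a holomorphic chart onto the unit ball in which $\omega$ is equivalent to the Euclidean metric, with uniform constants. This holds for complete metrics with bounded curvature and positive injectivity radius.

Cutting off $\log|z|^2$ gives $\nu_0\in(0,\frac12]$ and functions $w_y\le0$, smooth outside $y$ and compactly supported in a chart around $y$, such that
$$dd^cw_y\ge-\omega/2,\qquad w_y=\nu_0\log|z|^2\ \text{ near }y.$$
Here $y$ ranges over $X$ in case (II), and over a given compact set in case (I).

**(0.3)** A class is *nef on* a closed set $Q$ if for every $\varepsilon>0$ it has a smooth representative $\ge-\varepsilon\omega$ near $Q$. In case (I), *nef* means nef on every compact set. In case (II) it means nef on $X$. We fix a smooth form representing $\alpha$ and call it $\alpha$ as well.

A compact analytic set is *$\alpha$-trivial* if $\alpha$ pulls back to zero in $H^2(T,\mathbf R)$ for every compact Kähler manifold $T$ mapping into it. It suffices to check this for finitely many $T$ which cover the set, since surjections of compact Kähler manifolds are injective on cohomology. On every subvariety of an $\alpha$-trivial set, $A\equiv\omega$ is big. Hence $A$ is ample on such a set, by the Nakai–Moishezon–Grauert criterion.

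**(0.4)** A Kähler form $\beta$ on a manifold $M$ *has barriers* if, for every compact set and every $T$, there is a smooth compactly supported $\beta$-psh function $\sigma\le0$ with $\sigma\le-T$ on that set.

If $\rho\ge0$ is a smooth psh exhaustion, then every $\beta\ge dd^ce^\rho$ has barriers: take $\sigma=h(\rho)$ with $h'$ and $h''$ small. In case (II) every $\beta\ge\omega$ has barriers. Indeed, smoothing the distance function by a partition of unity gives an exhaustion $\rho$ with $d\rho$ and $dd^c\rho$ bounded.

Let $\mathcal P(\beta)$ be the convex set of bounded, compactly supported $\beta$-psh functions $u\le0$. Integration by parts on $\mathcal P(\beta)$ produces no boundary terms. So the calculus of [BT82] and [BBGZ13] applies as on a compact manifold. In particular, the energy
$$\mathcal E(u)=\frac1{n+1}\sum_{j=0}^n\int u\,\beta_u^j\wedge\beta^{n-j}$$
is concave, and
$$\mathcal E(u)-\mathcal E(v)=\frac1{n+1}\sum_{j=0}^n\int(u-v)\,\beta_u^j\wedge\beta_v^{n-j}\le\int(u-v)\,\beta_v^n .$$

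**(0.5)** Let $f:U\to Y$ be a proper map from an $n$-dimensional manifold, with $-K_U$ $f$-ample. We use two facts from [Na87], [Ka91], [Fu22].

First, $R^if_*\mathcal O_U=0$ for $i>0$. So near a fiber every real class of degree 2 is a real combination of Chern classes of line bundles.

Second, every curve in a fiber is numerically equivalent, near that fiber, to a positive combination of rational curves $C$ in the fiber with $-K_U\cdot C\le2n$.

## 1. Formal functions

**(1.1)** In this section $X$ is any connected complex manifold of dimension $n$. We fix non-empty compact connected analytic sets
$$Z_0\subset Z_1\subset\dots\subsetneq X$$
on which $A$ is ample, and put $Z_\infty=\bigcup Z_k$.

A coherent ideal $\mathfrak c$ is *admissible* if $V(\mathfrak c)$ lies in some $Z_k$. A *formal section* of $A^j$ is an element of $\varprojlim H^0(A^j\otimes\mathcal O_X/\mathfrak c)$, the limit being taken over admissible $\mathfrak c$.

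Let $\pi:X'\to X$ be a log resolution of $\mathfrak c$, with $\mathfrak c\mathcal O_{X'}=\mathcal O(-D)$. We say that $\mathfrak c$ has *cost* $\le c$ if
$$(c\,\pi^*A-D)\cdot C\ge0\quad\text{for all curves }C\subset\pi^{-1}(Z_\infty).$$
Costs are non-negative, and are extended additively to formal products $\prod\mathfrak c_i^{s_i}$ with real exponents $s_i\ge0$. If $A^j\otimes\mathfrak c$ is generated by formal sections, then $\mathfrak c$ has cost $\le j$.

We assume:

**(H)** *There is $c_0\ge1$ such that $\mathfrak m_y$ has cost $\le c_0$ for all $y\in Z_\infty$, and such that for every $k\ge1$ there is an ideal $\mathfrak a_k\subset I_{Z_{k-1}}^k$ of cost $\le c_0$ with $V(\mathfrak a_k)=Z_k$.*

**1.2 Lemma.** *Let $\mathfrak d,\mathfrak e$ be formal products of admissible ideals whose costs add up to less than $j+1$. Then*
$$H^i\big(A^j\otimes\mathcal J(\mathfrak d)/\mathcal J(\mathfrak{de})\big)=0\qquad(i>0),$$
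*and every section of this sheaf lifts to a formal section of $A^j$ lying in $\mathcal J(\mathfrak d)$.*

**Proof.** Take a projective log resolution which is an isomorphism outside the zero sets. Let $E=\sum E_i$ be the preimage of these sets; the $E_i$ are projective. Let $D,D'$ be the divisors of $\mathfrak d,\mathfrak e$.

Choose a small general effective $\mathbf R$-divisor $G$ with support $E$ such that $-G$ is $\pi$-ample. Put $F_t=D+tD'+G$ for $0\le t\le1$. Then $(j+1)\pi^*A-F_t$ is ample on $E$, and
$$\lfloor F_0\rfloor=\lfloor D\rfloor,\qquad\lfloor F_1\rfloor=\lfloor D+D'\rfloor.$$
Since $G$ is general, $\lfloor F_t\rfloor$ jumps by one component $E_i$ at a time. At such a jump, the sheaf $\mathcal O(K_{X'/X}+j\pi^*A-\lfloor F_t\rfloor)$ drops by a line bundle on $E_i$ of class
$$K_{E_i}+\{F_t\}|_{E_i}+\big((j+1)\pi^*A-F_t\big)|_{E_i}.$$
This has no higher cohomology, by Kawamata–Viehweg. Local vanishing now gives the first claim.

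By (H) and Skoda's theorem, given $s>0$ and an admissible $\mathfrak c$, we have $\mathcal J(\mathfrak a_k^s)\subset\mathfrak c$ for large $k$. We can therefore multiply $\mathfrak{de}$ successively by factors $\mathfrak a_{k_i}^{s_i}$, with $\sum s_i$ as small as we like, so that the resulting multiplier ideals are cofinal. By the vanishing of $H^1$, a section lifts at each step. ∎

We fix an integer $l\ge2nc_0$, and put $L=A^l$ and $\mathcal J_k=\mathcal J(\mathfrak a_k)$.

**1.3 Corollary.** *Let $j\ge1$. The formal sections of $L^j$ separate points and tangent vectors of $X$ along $Z_\infty$, and $L^j\otimes\mathcal J_k$ is generated by formal sections.*

**Proof.** Apply (1.2) with $\mathfrak d=\mathcal O_X$ and $\mathfrak e=\mathfrak m_y^{n+1}$ or $\mathfrak m_y^n\mathfrak m_{y'}^n$. Then apply it with $\mathfrak d=\mathfrak a_k$ and $\mathfrak e=\mathfrak m_y^n$, noting that $\mathcal J(\mathfrak a_k\mathfrak m_y^n)\subset\mathfrak m_y\mathcal J_k$. ∎

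**1.4 Proposition.** *Any two points of $Z_\infty$ lie on a connected 1-cycle in $Z_\infty$ of $A$-degree at most $d=d(n,c_0)$. The sequence $(Z_k)$ is stationary.*

**Proof.** Let $x\neq y$ be points of $Z_\infty$. Put $s=1/(2(n+1)l)$ and $q=n/s$. Let $\mathfrak b$ be the ideal generated by the formal sections of $L^{n+1}$ which vanish to order $q$ at $x$ and at $y$. By (1.3) it contains $\mathcal J_k$ for large $k$. So it is admissible, and $\mathfrak b^s$ has cost $\le\frac12$.

The projective scheme $N=V(\mathcal J(\mathfrak b^s))$ contains $x$ and $y$. By (1.2), its functions lift to formal functions, and these are constant on the connected reduced sets $Z_k$. Hence $N$ is connected.

Again by (1.2), the sheaves $L^j|_N$, $j\ge0$, have no higher cohomology, and all sections of $L^{n+1}|_N$ lift. The formal sections defining $\mathfrak b$ vanish on $N$. Therefore
$$0\le\chi(N,L^j)\le h^0(N,L^{n+1})\le2\binom{q+n-1}{n}\qquad(0\le j\le n).$$
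So $L^{n+1}$ embeds $N$ into a projective space of bounded dimension, with one of finitely many Hilbert polynomials. The number and the degrees of the components of $N$ are thus bounded. Taking linear sections gives the first claim.

Suppose that an irreducible curve $C\subset Z_\infty$ meets $Z_{k-1}$ but does not lie in $Z_k$. Applying the cost of $\mathfrak a_k$ to its strict transform, we get
$$c_0\,A\cdot C\ge k.\tag{1.4.1}$$
Take $k_1>c_0d$. A connected cycle of degree $\le d$ meeting $Z_0$ has at most $d$ components, so by (1.4.1) it lies in $Z_{k_1+d}$. Hence $Z_\infty=Z_{k_1+d}$. ∎

From now on we write $Z=Z_\infty$.

**1.5 Proposition.** *The formal functions vanishing on $Z$ generate an ideal containing a power of $I_Z$.*

**Proof.** Suppose not. Then there is a formal arc $\gamma(t)$, centered at a point $z\in Z$ and not contained in $Z$, along which all formal functions are constant.

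We work on $X\times\mathbf C$ along $Z\times0$. Formal sections there are power series in $t$ whose coefficients are formal sections along $Z$. The ideals $\mathcal J_k+(t^k)$ have cost $\le l$ and are arbitrarily deep, so (1.2) applies.

Let $\Gamma$ be the graph of $\gamma$, and let $\Gamma_0$ be the graph of the constant arc $z$. Put $s=1/(2l)$ and $q=2n/s$. Let $V$ be the $\mathbf C[[t]]$-module of formal sections of $L$. Let $V_0\subset V$ consist of those vanishing to order $q$ along $\Gamma$ and $\Gamma_0$, and let $\mathfrak b$ be the formal ideal generated by $V_0$.

(a) The quotient $V/V_0$ embeds into the module of jets along $\Gamma$ and $\Gamma_0$, which is free of finite rank. The images there of the formal sections of $L\otimes\mathcal J_k$ tend to zero $t$-adically as $k\to\infty$. By Artin–Rees, these sections lie in $V_0+tV$ for large $k$. Hence
$$\mathcal J_k\subset\mathfrak b+(t).$$
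So $t$ generates an ideal of definition of $V(\mathfrak b)$. By Grothendieck's existence theorem, $V(\mathfrak b)$ is the completion of a projective $\mathbf C[[t]]$-scheme $W$. The arcs $\Gamma$ and $\Gamma_0$ are sections of $W$.

(b) These sections meet different connected components of the generic fiber. Indeed, on that fiber $V(I_Z\mathcal O_W)$ contains $\Gamma_0$ but not $\Gamma$. If they were connected, some irreducible curve $C$ in the generic fiber would meet $V(I_Z\mathcal O_W)$ without lying in it. For large $k$, the sheaf $L\otimes\mathcal J_k\mathcal O_W$ is globally generated, $V(\mathcal J_k)=Z$, and $\mathcal J_k\subset I_Z^{k-n}$. Thus $L\cdot C\ge k-n$ for all large $k$, which is absurd.

Clearing the denominator of an idempotent, we obtain $e\in H^0(W,\mathcal O_W)$ with $e|_\Gamma=t^N$ and $e|_{\Gamma_0}=0$.

(c) The ideal $\mathfrak b_m=\mathfrak b+(t^m)$ is admissible, of cost $\le l$, and contained in $\mathcal J(\mathfrak b_m^s)$. By (1.2) there is a formal function $F=\sum F_it^i$ congruent to $e$ modulo $\mathcal J(\mathfrak b_m^s)$.

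Choose coordinates $(x,t)$ in which $\Gamma$ is given by $x=0$ modulo $t^m$. Then $\mathfrak b_m\subset(x)^q+(t^m)$. The multiplier ideal of the right hand side, with exponent $s$, is monomial. It contains $t^a$ only if
$$\frac nq+\frac{a+1}m>s,$$
that is, only if $a+1>ms/2$. The same holds along $\Gamma_0$. For large $m$ we conclude that
$$F(\gamma(t),t)-F(z,t)\equiv t^N\pmod{t^{N+1}}.$$
So some $F_i$ is not constant along $\gamma$, a contradiction. ∎

## 2. A local contraction theorem

Let $Z\subset X$ be a compact analytic set with $A|_Z$ ample. Extend smoothly the sections of a power of $A$ which embeds $V(I_Z^3)$. This gives a metric on $A$ whose curvature $\varpi$ is positive near $Z$. We fix a relatively compact neighborhood $U$ of $Z$ with $\varpi>0$ on $\overline U$.

**2.1 Lemma.** *There is $p=p(n)$ with the following property. Let $g$ be a smooth map from an open subset of $U$ to $\mathbf C^N$, and let $0<4\delta<b\le1$. Suppose that $\{|g|^2\le b\}$ is compact, and that on this set*
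$$|dg|\le C_1,\qquad\|\bar\partial g\|_{C^2}\le\varepsilon\le1.$$
*Then there is a smooth map $g'$ on $\{|g|^2<b-4\delta\}$ with*
$$\|g'-g\|_{C^1}\le C\delta^{-p}\varepsilon,\qquad\|\bar\partial g'\|_{C^2}\le C\delta^{-p}\varepsilon^{3/2},$$
*where $C$ depends only on $U,\varpi,N,C_1$.*

**Proof.** Put $s=|g|^2$, so that $i\partial\bar\partial s\ge-C_2\varepsilon\varpi$. Choose a smooth function $\chi$ which vanishes on $(-\infty,b-3\delta]$, with $0\le\chi''\le1$ and $\chi''=1$ on $[b-2\delta,b]$. Multiply the metric of $A$ by $e^{-\chi(s)/(2C_2\varepsilon)}$. On $\Omega=\{s<b\}$ its curvature becomes
$$\Theta\ge\tfrac12\varpi+(2C_2\varepsilon)^{-1}\chi''(s)\,i\partial s\wedge\bar\partial s .$$
We use $\Theta$ as the Kähler metric on $\Omega$, and regard $(0,q)$-forms as $A$-valued $(n,q)$-forms.

Let $\eta$ be a component of $\bar\partial g$; then $\|\eta\|_{L^2}\le C\varepsilon$. For compactly supported $(0,1)$-forms $\sigma$, the Bochner–Kodaira inequality reads
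$$\|\sigma\|^2\le\|\bar\partial\sigma\|^2+\|\bar\partial^*\sigma\|^2.$$
So the Dirichlet problem $\square\sigma=\eta$ has a weak solution, which is smooth in $\Omega$. With $u=\bar\partial^*\sigma$ and $v=\bar\partial\sigma$ we get
$$\eta=\bar\partial u+\bar\partial^*v,\qquad\|u\|+\|v\|\le C\varepsilon,\qquad\bar\partial\bar\partial^*v=0 .$$

Let $\zeta$ be a cut-off function of $s$, equal to 1 for $s\le b-2\delta$ and to 0 for $s\ge b-\delta$. We can arrange $|\bar\partial\zeta|_\Theta\le C\varepsilon^{1/2}/\delta$. Integration by parts gives
$$\|\zeta\bar\partial^*v\|^2=\langle v,2\zeta\,\bar\partial\zeta\wedge\bar\partial^*v\rangle,$$
hence $\|\zeta\bar\partial^*v\|\le C\varepsilon^{3/2}/\delta$.

On $\{s<b-3\delta\}$ the metrics are the original ones, and $\bar\partial^*v$ is harmonic. Apply interior elliptic estimates on balls of radius $\delta/C$, first to $\bar\partial^*v$ and then to $u$. Subtracting $u$ from the corresponding component of $g$ proves the lemma. ∎

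**2.2 Theorem.** *Let $X$ be a connected complex manifold, and let $Z\subsetneq X$ be a compact connected analytic set on which $-K_X$ is ample. The following are equivalent.*

*(a) $Z$ is, as a set, a fiber of a proper map $f$ from a neighborhood of $Z$ onto a normal Stein space, with $f_*\mathcal O=\mathcal O$ and $-K_X$ $f$-ample.*

*(b) There are ideals $\mathfrak a_k\subset I_Z^k$ with zero set $Z$ whose costs, tested on the curves over $Z$, are bounded.*

For instance, (b) holds for a submanifold with nef conormal bundle.

**Proof.** If (a) holds, then the powers of the ideal of the fiber have cost 0.

Assume (b). Since $A$ is ample on $V(I_Z^2)$, the costs of the ideals $\mathfrak m_y$ are bounded. So (H) holds with $Z_k=Z$. By (1.5), finitely many formal functions vanishing on $Z$ generate an ideal containing some $I_Z^r$.

Patch local holomorphic representatives of these functions modulo $I_Z^m$ by a partition of unity. For $m>r$ this gives a smooth map $g$ near $Z$, vanishing on $Z$, such that $|g|\ge C^{-1}|I_Z|^r$. The form $\bar\partial g$ and its first two derivatives are $O(|I_Z|^{m-2})$. Thus the sets $\{|g|^2\le b\}$ form a basis of compact neighborhoods of $Z$. Fixing $m$ large, we have
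$$\|\bar\partial g\|_{C^2}\le b^{4p+8}\quad\text{on }\{|g|^2\le b\}$$
for all small $b$.

Start from $g_0=g$ and a small $b_0$, and apply (2.1) repeatedly with
$$\delta_j=2^{-j}b_0/20,\qquad b_{j+1}=b_j-5\delta_j,\qquad\varepsilon_0=b_0^{4p+8},\qquad\varepsilon_{j+1}=\varepsilon_j^{5/4}.$$
The numbers $\delta_j^{-p-1}\varepsilon_j^{1/4}$ are uniformly small when $b_0$ is small. Hence $\|\bar\partial g_{j+1}\|_{C^2}\le\varepsilon_{j+1}$ and $\|g_{j+1}-g_j\|_{C^1}\le\delta_j/10$, so the hypotheses of (2.1) persist.

The limit $G$ is holomorphic on $\{|g|^2<b_0/4\}$, and $|G-g|\le b_0/100$. So $G$ maps the neighborhood $\{|G|<\sqrt{b_0}/4\}$ of $Z$ properly to a ball.

The set $Z$ lies in a connected component $Z'$ of a fiber of $G$. Repeat the construction in smaller and smaller neighborhoods. The sets $Z'$ form a decreasing sequence of compact analytic sets with intersection $Z$, so eventually $Z'=Z$. The Stein factorisation of $G$ is then the required map. ∎

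## 3. Poles along $\alpha$-trivial sets

We start with a computation. Let $D$ be an effective $\mathbf R$-divisor with compact support in an $n$-dimensional manifold. Put $\lambda=\log|s_D|^2$ for a smooth metric, so that $dd^c\lambda=[D]-\Theta$. Let $\gamma$ be a closed form near $D$ with $\gamma\ge0$ and $\gamma\ge\Theta$. For $t\ge t'\gg0$, Stokes' theorem gives
$$\int_{\{\lambda\le-t'\}}\big(\gamma+dd^c\max(\lambda,-t)\big)^n=\int_{\{\lambda\le-t'\}}(\gamma-\Theta)^n+\mu(\gamma,D),\tag{$*$}$$
where
$$\mu(\gamma,D)=\sum_{j=0}^{n-1}D\cdot\gamma^j\cdot(\gamma-D)^{n-1-j}.$$

**3.1 Lemma.** *Let $\beta$ be a Kähler form with barriers on a connected manifold $M$. Let $\mathfrak c\ne0$ be an ideal with compact zero set, and let $D$ be its divisor on a log resolution $\pi$. Let $\theta\ge\Theta$ be a Kähler form near $D$, and put*
$$\Lambda=1+\mu(\pi^*\beta+\theta,D).$$
*If $\int_M\beta^n>\Lambda$, then there is a $\beta$-psh function $u\le0$ with $u\le\log|\mathfrak c|^2+O(1)$ which has the following property.*

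*Whenever $w\le0$ is $\beta$-psh with compact support, $e^w$ is continuous, and $u\le2w+O(1)$, we have*
$$\int_{\{w\le-t\}}\beta^n_{\max(w,-t)}\le\Lambda\qquad(t\gg0).$$

**Proof.** Put $\gamma=\pi^*\beta+\theta$. Choose $t'$ so that the first term on the right of $(*)$ is at most 1. Define $g_T=\max(\lambda+t',-T)$ on $\{\lambda\le-t'\}$ and $g_T=0$ elsewhere. This is a continuous function on $M$.

Let $u_T$ be the largest $\beta$-psh function $\le g_T$. Since $\beta$ has barriers, $u_T\in\mathcal P(\beta)$. By balayage, $\beta_{u_T}^n$ is carried by $\{u_T=g_T\}$.

On $\{\lambda<-t'\}$ both functions $u_T\le g_T$ are $\gamma$-psh. Demailly's inequality for the Monge–Ampère measure of a maximum gives
$$\beta^n_{u_T}\le\gamma_{u_T}^n\le\gamma^n_{g_T}$$
on their contact set in this region. So by $(*)$, the mass of $\beta_{u_T}^n$ on $\{u_T<0\}$ is at most $\Lambda$. The comparison principle now yields
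$$\int_{\{u_T<v-1\}}\beta_v^n\le\Lambda\qquad\text{for all }v\in\mathcal P(\beta).\tag{3.1.1}$$

Take $v=0$ and a compact set of volume $>\Lambda$. We see that $\sup u_T\ge-1$ on this set. So the decreasing limit $u=\lim u_T$ is $\beta$-psh, and it has the required pole.

Finally let $w$ be as in the statement. For large $t$ we have $u<-t-1$ on the compact set $\{w\le-t\}$. By upper semicontinuity, the same holds for $u_T$ when $T$ is large. Now apply (3.1.1) with $v=\max(w,-t)$. ∎

We return to a manifold $(X,\omega)$ of kind (I) or (II). In case (I) put $Q=\{\psi\le c\}$, and let $M$ denote a sublevel set with $Q\subset M\subset X_{c+1}$. In case (II) put $Q=M=X$.

**3.2 Lemma.** *There is a constant $C_0$, depending only on $X,\omega,Q$, with the following property. Let $\gamma$ be a smooth closed real $(1,1)$-form on $X$, and let $u$ be $\gamma$-psh on $M$. Then there is a $(\gamma+C_0\omega)$-psh function $\tilde u$ on $M$, with $e^{\tilde u}$ continuous, such that locally*
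$$\tilde u=\log|\mathcal J(u)|^2+O(1).$$

**Proof.** This is Demailly's construction [De92]; we have to check that the constant is uniform. Take concentric coordinate balls $B_i''\Subset B_i'\Subset B_i$. In case (I) finitely many $B_i''$ cover $X_{c+1}$. In case (II) the $B_i''$ form a locally finite cover of $X$ by uniform charts.

The sets $B_i\cap M$ are pseudoconvex. Write $\gamma=dd^cp_i$ on $B_i$, and put
$$b_i(a)=\sup\Big\{\log|g(a)|^2\ :\ g\in\mathcal O(B_i\cap M),\ \int_{B_i\cap M}|g|^2e^{-u-p_i}\omega^n\le1\Big\}-p_i(a).$$
This function is $\gamma$-psh and has the singularities of $\mathcal J(u)$.

Let $a\in B_i'\cap B_j'\cap M$. On a ball of uniform radius around $a$ we can write $p_j-p_i=\log|e|^2$ with $e$ holomorphic. Cut off $ge$ in this ball. Then solve $\bar\partial$ on $B_j\cap M$ by Hörmander's estimate, with the weight $u+p_j+n\log|z-a|^2$. The correction vanishes at $a$. Hence $|b_i-b_j|\le C$ on $B_i'\cap B'_j\cap M$, with $C$ independent of $u,\gamma,M$.

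Now put $\tilde u=\max_i(b_i+(C+1)\theta_i)$. Here $\theta_i$ is a cut-off function supported in $B_i'$ and equal to 1 on $B_i''$, and the maximum is taken over those $i$ for which the point lies in $B_i'$. ∎

For the rest of this section we assume that $\alpha$ is nef on $Q$. We exclude the case where $X$ is compact and $\alpha=0$. Then $X$ is Fano, and its contraction is the constant map.

**3.3 Proposition.** *Let $S\subset Q$ be compact, connected and $\alpha$-trivial, and let $k\ge1$. For suitable $m$ and $M$ there is an $(m\alpha+(C_0+3)\omega)$-psh function $\tilde u$ on $M$, with $e^{\tilde u}$ continuous, such that:*

*(a) the connected component $Z$ of $\{\tilde u=-\infty\}$ containing $S$ is compact, $\alpha$-trivial and contained in $Q$;*

*(b) near $Z$ we have $\tilde u=\log|\mathfrak a|^2+O(1)$ for an ideal $\mathfrak a\subset I_S^k$.*

**Proof.** Put $\gamma_m=m\alpha+(3-\frac1m)\omega$. Choose a decreasing sequence of sets $M_m$ as above with two properties:

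- the class of $\gamma_m$ contains a Kähler form $\beta_m\ge\omega$ on $M_m$;
- the class of $\gamma_{m+1}-\gamma_m$ contains a semipositive form on $M_{m+1}$.

We may work on the connected component containing $S$, and use smooth potentials on the other components. In case (I) let $\rho\ge0$ be a psh exhaustion of $M_m$. We are free to add multiples of $dd^ce^\rho$ to $\beta_m$, so we may assume that $\beta_m$ has barriers.

We apply (3.1) to $\beta_m$ and $\mathfrak c=I_S^{k+n}$. Since $S$ is $\alpha$-trivial, *the number $\Lambda$ is bounded independently of $m$ and of the representative $\beta_m$.*

The volume condition holds for large $m$. If $M_m$ is not compact, its volume is infinite in case (II), and can be made arbitrarily large in case (I). If it is compact, then $\alpha\cdot\omega^{n-1}>0$, so the volume tends to infinity with $m$.

Let $\mathcal A_m$ be the set of $\gamma_m$-psh functions on $M_m$ which are $\le\log|\mathfrak c|^2+O(1)$. Put
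$$B_m=\bigcap_{v\in\mathcal A_m}\{\nu(v)\ge1\}.$$
By Siu's theorem this is a proper analytic subset. It contains $S$, and $B_{m+1}\subset B_m$. For every choice of $\beta_m$, the function $u$ of (3.1) has Lelong number $\ge1$ at each point of $B_m$.

*Step 1: the connected component $B_m^0$ containing $S$ is compact.*

In case (II), suppose that $B_m$ is not compact. Choose $N$ points $y_i\in B_m$ such that the $w_{y_i}$ have disjoint supports, and put $w=\sum w_{y_i}$. By (3.1) and $(*)$ we get $N\nu_0^n\le\Lambda$. This is absurd for large $N$.

In case (I), suppose that $\rho$ takes infinitely many values on some compact part of $B_m$. Choose $N$ points $y_i$ there with distinct values. Put $w=\sum\zeta_i(\rho)w_{y_i}$, where the cut-off functions $\zeta_i$ have disjoint compact supports and $\zeta_i=1$ near $\rho(y_i)$. Since $w_{y_i}$ is smooth on the support of $\zeta_i'(\rho)$, we have
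$$dd^cw\ge-\omega-C\,dd^ce^\rho$$
for some $C$. Add $C\,dd^ce^\rho$ to $\beta_m$. We obtain again $N\nu_0^n\le\Lambda$, which is absurd. So $\rho$ is constant on $B_m^0$. Hence $B_m^0$ is compact and lies in $Q$.

The decreasing sequence $B_m^0$ is therefore stationary. Call its limit $B$.

*Step 2: $B$ is $\alpha$-trivial.*

We may assume $n\ge2$. On a log resolution $\pi$ of $I_B$, choose an effective divisor $F$ with support $\pi^{-1}(B)$ such that $-F$ is $\pi$-ample. For a suitable metric and small $\epsilon>0$, the function $w=\epsilon\log|s_F|^2$ is non-positive with compact support, and $\omega'=\pi^*\omega-\epsilon\Theta_F$ is Kähler. We also require $2\epsilon F\le F_{\rm red}$.

Lelong numbers do not decrease under pull-back, so $u\le2w+O(1)$. By (3.1) and $(*)$, for all large $m$,
$$\Lambda\ge\mu(\pi^*\beta_m,\epsilon F)\ge\epsilon F\cdot\pi^*\beta_m\cdot\omega'^{\,n-2}\ge m\,\epsilon F\cdot\pi^*\alpha\cdot\omega'^{\,n-2}.$$
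So the nef class $\pi^*\alpha$ has degree zero on every component of $F$. It therefore vanishes on each of them, which proves Step 2.

Now fix a large $m$. By noetherianity, the maximum $v$ of finitely many elements of $\mathcal A_m$ satisfies $\{\nu(v)\ge1\}=B$ near $B$. Then $\mathcal J(v)\subset I_S^k$, and $V(\mathcal J(v))\subset B$ near $B$. It remains to apply (3.2) to $v$. ∎

**3.4 Theorem.** *Every $x\in Q$ lies in a compact connected $\alpha$-trivial set $Z(x)\subset Q$ with the following properties.*

*(a) $Z(x)$ contains every irreducible curve $C$ with $\alpha\cdot C=0$ which meets it.*

*(b) $Z(x)$ is a fiber of a contraction of a neighborhood, as in (2.2.a).*

*(c) Any two points of $Z(x)$ lie on a connected 1-cycle in $Z(x)$ of area at most $d$, where $d$ does not depend on $x$.*

**Proof.** Put $Z_0=\{x\}$. Obtain $Z_k$ and $\mathfrak a_k$ from (3.3) with $S=Z_{k-1}$.

Let $C$ be an irreducible curve in a log resolution of $\mathfrak a_k$, with $\pi^*\alpha\cdot C=0$, and suppose that $C$ meets the divisor $D$ of $\mathfrak a_k$. The current
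$$\pi^*\big(m\alpha+(C_0+3)\omega+dd^c\tilde u\big)-[D]$$
is positive and has bounded potentials near $D$. So its degree on $C$ is non-negative. Since $\pi^*\omega\cdot C=\pi^*A\cdot C$, this says that
$$D\cdot C\le(C_0+3)\,\pi^*A\cdot C.$$
Thus $\mathfrak a_k$ has cost $\le C_0+3$. In the same way, $w_y$ shows that $\mathfrak m_y$ has cost $\le1/\nu_0$.

So (H) holds, with $c_0$ independent of $x$. Put $Z(x)=Z_\infty$. Then (1.4) gives compactness and (c), and (2.2) gives (b). The displayed inequality proves (1.4.1) for every curve of $\alpha$-degree zero, which gives (a). ∎

## 4. A nefness theorem

**4.1 Theorem.** *Let $\beta_0$ be a Kähler form with barriers on $M$, let $Q'\subset M$ be compact, and let $k>0$. Suppose that for every $x_0\in Q'$ there is a $\beta_0$-psh function $u$ on $M$, with $e^u$ continuous, which has an isolated pole at $x_0$ and satisfies $u\le(k+2)\log|z-x_0|^2+O(1)$. Then*
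$$c_1(K_M)+\tfrac{2(n+1)}k\{\beta_0\}$$
*is nef on $Q'$.*

**Proof.** *Step 1: normalisation.* Let $p_0$ be a potential of $2\beta_0$ on a small coordinate ball around $x_0$. For $x$ near $x_0$, compare $u$ with
$$(k+1)\log|z-x|^2-p_0-C.$$
For large $C$, the latter function is the smaller one near the boundary of the ball. For small $\delta$ and $|x-x_0|<\delta/2$, it is the larger one near $|z-x|=\delta$. Take the latter function on $\{|z-x|\le\delta\}$, the maximum of the two on the rest of the ball, and $u$ outside.

After rescaling $z$ and changing $p_0$ by a constant, this gives $2\beta_0$-psh functions $u_x$, for $x$ in a neighborhood $V$ of $x_0$, with
$$u_x+p_0=(k+1)\log|z-x|^2\quad\text{on }B_x=\{|z-x|<1\}.$$

Cover $Q'$ by finitely many such $V$. Smooth the maximum of $0$ and the corresponding functions $u$ by Richberg's theorem, and add a large constant. We get a smooth function $f$ with $dd^cf\ge-\frac32\beta_0$, such that $f\ge u_x$ on $M$ and $p:=p_0+f\ge0$ on $B_x$ for all $x$.

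The form $\beta=2\beta_0+dd^cf$ has barriers. Replace $u_x$ by $u_x-f$, and then, outside $B_x$, by its maximum with a deep barrier. Now $u_x\le0$ is $\beta$-psh, is supported in a fixed compact set, and is uniformly bounded outside $B_x$. On $B_x$ we have $\beta=dd^cp$ and $u_x+p=(k+1)\log|z-x|^2$.

Let $G$ be a bounded psh function on $B_x$ with $(k+1)\log|z-x|^2\le G\le0$. Define $\hat G\in\mathcal P(\beta)$ as $G-p$ on $B_x$ and as $u_x$ outside. By (0.4),
$$\mathcal E(\hat G)=\mathcal E(\hat0)+\frac1{n+1}\int_{B_x}G\,(dd^cG)^n,\tag{4.1.1}$$
and $\mathcal E(\hat0)$ is bounded uniformly in $x$.

*Step 2: a function of charts.* Let $h:(\mathbf C^n,0)\to(M,x)$ be a biholomorphic germ. Let $\sigma_r$ be the uniform probability measure on the sphere of radius $r$. For small $r$ put
$$J_r(h)=\sup_{v\in\mathcal P(\beta)}J_r(h,v),\qquad J_r(h,v)=\mathcal E(v)-k^n\!\int(v+p)\circ h\;d\sigma_r .$$
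We claim that $J_r(h_t)$ is superharmonic in $t$ for every holomorphic family $h_t$ near the closed unit disc $\overline\Delta$. It is clearly lower semicontinuous.

Let $a(t)<J_r(h_t)$ be a continuous function on $\partial\Delta$. By concavity and a partition of unity, we find a finite combination $v_t=\sum\theta_i(t)v_i\in\mathcal P(\beta)$ with $J_r(h_t,v_t)>a(t)$ on $\partial\Delta$.

Let $\Phi$ be the Perron envelope of the non-positive $\beta$-psh functions on $M\times\Delta$ with boundary values $\le v_t$. It lies below the Poisson extension of $v_t$, and above a fixed barrier. It also lies above
$$v_{t_0}+C_\epsilon\mathrm{Re}(t\bar t_0-1)-\epsilon$$
for every $t_0\in\partial\Delta$ and $\epsilon>0$. Hence $\Phi_t\in\mathcal P(\beta)$, the supports lie in a fixed compact set, and the boundary values are attained uniformly. Walsh's translation argument in the variable $t$ shows that $t\mapsto\Phi_t$ is continuous for the supremum norm.

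By balayage, $(\beta+dd^c\Phi)^{n+1}=0$. The direct image of this measure on $\Delta$ is $(n+1)\,dd^c\mathcal E(\Phi_t)$, so $\mathcal E(\Phi_t)$ is harmonic. On the other hand, $\int(\Phi_t+p)\circ h_t\,d\sigma_r$ is subharmonic in $t$. So $J_r(h_0,\Phi_0)$ is at least the mean of $a$, which proves the claim.

Put $\kappa=k^{n+1}/(n+1)$ and
$$W_r(h)=-J_r(h)-\kappa\log|r^n\det h'(0)|^2 .$$

*Step 3: $W_r(h)\ge-C$ for $h(\zeta)=x+\zeta$.* Let $G=k\max(\log|z-x|^2,\log r^2)$. Then $\beta_{\hat G}^n=k^nh_*\sigma_r+\tau$, where the measure $\tau$ lives outside $B_x$. For every $v\in\mathcal P(\beta)$, (0.4) gives
$$J_r(h,v)\le J_r(h,\hat G)+\int(v-u_x)\,d\tau\le J_r(h,\hat G)+C.$$
By (4.1.1), $J_r(h,\hat G)=\mathcal E(\hat0)-n\kappa\log r^2$. This proves the bound.

*Step 4: $\limsup_{r\to0}W_r(h)\le C$, with $C$ independent of $h$.* Let $P=h'(0)^{-1}$, and put
$$\ell=\log|z-x|^2,\qquad\ell'=\log|P(z-x)|^2.$$
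Let $\varpi,\varpi'$ be the Fubini–Study forms on $\mathbf P_{n-1}$ induced by $\ell,\ell'$. Then
$$\sum_{j=0}^{n-1}\int_{\mathbf P_{n-1}}(\ell'-\ell)\,\varpi^j\wedge\varpi'^{\,n-1-j}=\log|\det P|^2.\tag{4.1.2}$$
Indeed, by the cocycle property of the energy, the left side is a continuous homomorphism $GL_n(\mathbf C)\to\mathbf R$. It agrees with the right side on scalar matrices.

Choose $a>\max(0,k\sup(\ell'-\ell))$ and $0<\eta\le1$. For small $r$ we use
$$G=\max\big((k+\eta)\ell,\ k\ell'-a,\ k\log r^2-a\big).$$
The measure $(dd^cG)^n$ has mass $k^n$ on the ellipsoid $\ell'=\log r^2$. The rest of it lies on the hypersurface $\eta\ell=k(\ell'-\ell)-a$, where $G=(k+\eta)\ell$. This part projects to the measure
$$\eta\sum_{j=0}^{n-1}(k+\eta)^jk^{n-1-j}\,\varpi^j\wedge\varpi'^{\,n-1-j}$$
on $\mathbf P_{n-1}$. Hence (4.1.2) gives
$$\int G\,(dd^cG)^n=k^{n+1}\big(\log r^2+\log|\det P|^2\big)-(n+1)k^na+O_h(\eta).$$
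Moreover
$$\int G\circ h\,d\sigma_r=k\log r^2-a+O_h(r).$$
Inserting both into (4.1.1) and the definition of $J_r$, the terms containing $a$ cancel. We obtain
$$W_r(h)\le-\mathcal E(\hat0)+O_h(\eta)+O_h(r).$$
This proves the bound. For $h=x+g$ with a fixed germ $g$, the estimate is uniform in $x$.

*Step 5: conclusion.* For $x\in V$ put
$$W(x)=\sup_{h(0)=x}\ \limsup_{j\to\infty}W_{1/j}(h).$$
By Steps 3 and 4, $W$ is bounded. By Step 2, the function $x\mapsto W_r(x+g)$ is psh for each fixed $g$. By Fatou's lemma, the upper regularisation $W^*$ is psh.

Adding a pluriharmonic function $q$ to $p$ adds $k^nq$ to $W$. Passing to coordinates $z'$ subtracts $\kappa\log|\det\partial z'/\partial z|^2$. So the functions
$$\exp\big((W^*-k^np)/\kappa\big)$$
are the densities of a volume form near $Q'$. Its logarithm is locally bounded, and it induces a metric on $K_M$ of curvature $\ge-\frac{n+1}k\beta$.

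Finally, apply the construction of (3.2) to large multiples of the weight of this metric, and then apply Richberg's theorem. This smooths the metric near $Q'$ with an arbitrarily small loss of positivity. ∎

**4.2 Corollary.** *Let $Q$ be as in section 3, and let $\alpha$ be nef on $Q$. Suppose that $Q$ contains no rational curve $C$ with $\alpha\cdot C=0$ and $A\cdot C\le2n$. Then $\alpha$ is Kähler near every compact subset $Q'\subset Q$.*

**Proof.** By (3.4) and (0.5), every connected $\alpha$-trivial set in $Q$ is a point. For $x\in Q'$, (3.3) therefore gives an isolated pole of order $k+3$ at $x$, in a class $m\alpha+(C_0+3)\omega$. The gluing in Step 1 above gives poles of order $k+2$ at all nearby points.

Use finitely many $x$, and add smooth representatives of multiples of $\alpha$ which are $\ge-\omega$. The hypothesis of (4.1) then holds for a single class
$$\{\beta_0\}=m\alpha+(C_0+4)\{\omega\}.$$
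Since $c_1(K_X)=\alpha-\{\omega\}$, we conclude that
$$\Big(1+\frac{2(n+1)m}k\Big)\alpha-\Big(1-\frac{2(n+1)(C_0+4)}k\Big)\{\omega\}$$
is nef on $Q'$. As $C_0$ does not depend on $k$, it suffices to take $k$ large. ∎

## 5. Proof of the Main Theorem

**(5.1)** We prove (1) and (2). By (3.4.a), the sets $Z(x)$ form a partition of $X$ into the classes of points joined by chains of curves of $\alpha$-degree zero.

Fix $Z=Z(x)$ and a contraction $f:U\to Y_U$ with fiber $Z$. We claim that
$$f^{-1}f(y)=Z(y)\quad\text{for all }y\text{ near }Z.$$

Suppose first that fibers arbitrarily near $Z$ contain curves of non-zero $\alpha$-degree. By (0.5) we can choose these curves with $A\cdot C\le2n$. Since $A$ is positive near $Z$, their areas are bounded. By Bishop's theorem a subsequence converges to a cycle in $Z$, and its homology class is eventually constant. So $\alpha\cdot C=0$, a contradiction. The fibers of $f$ are connected and projective, hence $f^{-1}f(y)\subset Z(y)$.

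Suppose next that $y_i$ tends to $Z$ and $Z(y_i)\not\subset U$. By (3.4.c) there are connected cycles of bounded area and of $\alpha$-degree zero joining $y_i$ to $X\setminus U$. They stay in a compact set. In case (I) this is because $\psi$ is constant on them, and in case (II) because their diameters are bounded. A limit cycle is connected, meets $Z$ and leaves $U$. Since $\alpha$ is nef, all its components have $\alpha$-degree zero. This contradicts (3.4.a).

So $Z(y)\subset U$ for $y$ near $Z$. Since $Y_U$ is Stein, $f$ contracts $Z(y)$, and the claim follows.

The local contractions therefore glue to a proper map $\varphi:X\to Y$ onto a normal complex space, whose fibers are the sets $Z(x)$. The space $Y$ is Hausdorff, because every fiber has a basis of saturated neighborhoods. This proves (1), and (2) follows from (4.2).

**(5.2)** We prove (3). Suppose that $K_X$ is not nef on $Q=\{\psi\le b\}$. Let $t>0$ be the largest number such that $\omega+tK_X$ is nef on $Q$. This class is not Kähler near $Q$. Applying (4.2) to $\omega/t$, we find a rational curve $C\subset Q$ with
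$$0<A\cdot C\le2n,\qquad\omega\cdot C=t\,A\cdot C.\tag{5.2.1}$$
This is the first assertion.

Now let $c>b$. Let $\mathcal C$ be the set of rational curves $C\subset X_c$ with $0<A\cdot C\le2n$; it is not empty. For a closed real $(1,1)$-form $\omega'$ on $X$ which is close to $\omega$ on $X_{c+1}$, put
$$\tau=\min_{C\in\mathcal C}\frac{\omega'\cdot C}{A\cdot C}.$$
Curves of bounded area in a compact set lie in finitely many homology classes. So the minimum exists and is attained within a fixed finite set of classes. For general $\omega'$, all minimisers are therefore proportional as functionals on closed $(1,1)$-forms.

By (5.2.1), applied to $\omega'$, the class $\omega'+\tau K_X$ is nef on every compact subset of $X_c$. Apply (1) to $\omega'/\tau$ on each connected component of the weakly pseudoconvex manifold $X_c$. The resulting map contracts the minimisers. By (0.5), every contracted curve is numerically a positive combination of minimisers. So the map is an extremal contraction. ∎
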